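\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\theenumi}{\alph{enumi}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{kprop}{Key Proposition}
\newtheorem*{prob}{Problem}
\numberwithin{equation}{section}
\title{Growth and structure in products of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20D60, 20G35, 11B30}
\keywords{Approximate groups, direct products, growth, entropy}
\begin{document}
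\begin{abstract}
We show that a $K$-approximate subgroup $A$ of a direct product of any number
of linear groups of degree $d$ lies in $K^C$ cosets of a group that is soluble
modulo a finite normal subgroup, which is itself covered by $K^C$ translates
of $A$. The exponent $C$ depends on $d$ alone. Thus the soluble form of the
Helfgott--Lindenstrauss conjecture holds with polynomial bounds in $\GL_d(R)$,
uniformly over all reduced commutative rings $R$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
A finite subset $A$ of a group $G$ is a \emph{$K$-approximate subgroup} if
$1\in A=A^{-1}$ and $A\cdot A$ is covered by $K$ left translates of $A$. Finite
subgroups and symmetric arithmetic progressions are examples. Helfgott and
Lindenstrauss conjectured that all examples are built from finite groups and
nilpotent groups. Breuillard, Green and Tao \cite{BGT2} proved a qualitative
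form of this: $A$ lies in $O_K(1)$ cosets of a finite-by-nilpotent group.
Applications to growth and expansion call for a bound polynomial in $K$.

Such bounds are known in two quite different settings. The first is that of
linear groups of bounded degree over a field. Helfgott's theorem on
$\SL_2(\mathbb{Z}/p\mathbb{Z})$ \cite{He} was extended to simple groups of
bounded rank in \cite{BGT1} and \cite{PS}. A structure theorem in $\GL_d(F)$
followed, first with a soluble quotient (see \cite{PS2}) and then with a
nilpotent one \cite{EMPS}. The second setting is $G=(\mathbb{Z}/2\mathbb{Z})^N$.
Here Marton's conjecture, proved in \cite{GGMT}, says that $A$ lies in $K^C$
cosets of a subgroup no larger than $A$. The whole difficulty is to make $C$
independent of $N$.

It is natural to ask for the same independence when the factors are not abelian.

\begin{prob}
Let $A$ be a $K$-approximate subgroup of
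$\GL_d(F_1)\times\dotsb\times\GL_d(F_N)$, where the $F_i$ are fields. Is $A$ an
extension of a soluble approximate group by a finite group, up to a loss of
$K^C$ with $C$ depending only on $d$?
\end{prob}

As far as we know, this has been open even for $A_5^N$, where $A_5$ is the
alternating group. The theorems for fields give an exponent that grows with $N$.
The product theorems for square-free moduli in \cite{BGS}, \cite{Va} and
\cite{SGV} do allow many factors. However, they assume that $A$ is well
distributed with respect to subgroups, they measure growth in powers of the order
of the whole group, and they let each simple factor occur only a bounded number
of times. The work on function fields in \cite{LSG} requires the
irreducible factors of the modulus to have distinct degrees.

\subsection{Results}
We answer the question in the affirmative. A commutative ring is \emph{reduced}
if it has no non-zero nilpotent elements; any product of fields is reduced.
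We write $\Gamma^{(\ell)}$ for the $\ell$th derived subgroup of $\Gamma$.

\begin{main}
Let $R$ be a reduced commutative ring, and let $A$ be a $K$-approximate subgroup
of $\GL_d(R)$, with $K\geq 2$. Then there is a group
$\Gamma\leq\langle A\rangle$ such that $A$ is covered by $K^C$ cosets of
$\Gamma$, and $\Gamma^{(\ell)}$ is covered by $K^C$ translates of $A$.
Here $C$ and $\ell$ depend only on $d$.
\end{main}

In a product of many groups, the assumption that $A$ generates is of little use.
We replace it by a stronger one. Call $A\subset\Gamma$ \emph{diffuse in $\Gamma$}
if there is a random element $X$ of $A$ such that $\PP(X\in L)<199/200$ for
every proper subgroup $L$ of $\Gamma$.

\begin{kprop}
Let $A$ be a $K$-approximate subgroup of a finite group $\Gamma$, with $K\geq2$.
\begin{enumerate}
\item There is a subgroup $L\leq \Gamma$ such that $|A^2\cap L|\geq K^{-4}|A|$
and $A^2\cap L$ is diffuse in $L$.
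\item Suppose that $A$ is diffuse in $\Gamma$ and that
$\Gamma\leq\prod_{i\leq N}\GL_d(F_i)$, the fields $F_i$ being finite. Then
$\Gamma$ has a normal subgroup $\Gamma_*$ such that $A$ is covered by $K^C$
cosets of $\Gamma_*$, and $\Gamma_*^{(\ell)}$ by $K^C$ translates of $A$, where
$C$ and $\ell$ depend only on $d$.
\end{enumerate}
\end{kprop}

One consequence is a product theorem for arbitrary direct products of simple
groups of bounded rank (Cor.\ \ref{cor:product}). Another is a version of the
main theorem over all commutative rings, valid modulo a nilpotent normal subgroup
(Cor.\ \ref{cor:rings}).

\subsection{Techniques}
We start from the idea of \cite[\S4.1--4.2]{He}. If $A$ does not grow, counting
conjugates forces much of $A$ to lie in centralizers; yet a bounded number of
steps suffices to escape from a centralizer. In \S\ref{subs:central} we use this
in all coordinates at once. The escape is made at random, so that the same few
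words succeed in each coordinate with probability at least $1/2$.

To avoid a loss in each coordinate, we distribute $\log K$ along a normal series
by the chain rule for entropy (\S\ref{sec:entropy}). This is related to the trees
of \cite{BGS} and \cite{Va}, and more closely to the fibring inequalities of
\cite{GMT} and \cite{GGMT}. Lemma \ref{lem:fibre} adapts abelian results of
\cite{GMT}. The entropy estimate behind part (a) of the key proposition is in
the spirit of Gilmer's \cite{Gi}.

The non-abelian layers of $\Gamma$ are treated in \S\ref{sec:simple}, and the
abelian layers in \S\ref{sec:abelian}. There we use Fourier analysis on the group
itself, as in \cite{Go}, together with the affine conjugating trick of Pyber and
Szab\'o (see \cite{EMPS}) and the majority argument of Blum, Luby and Rubinfeld
(see \cite{BCLR}).

\subsection{Work to do}
We do not prove that the soluble quotient can be taken to be nilpotent, as it can
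over a field. Nor do we show that $\Gamma^{(\ell)}$ lies in a bounded power of
$A$. Finally, our constants deteriorate with the derived length of the soluble
sections involved. This is why we assume that $R$ is reduced.

\subsection{Further remarks}
The exponent $C$ must depend on $d$. This is shown by an example of Eberhard's
(see \cite{EMPS}). The set $[-T,T]^n\cdot S_n$ is a $2^n$-approximate subgroup of
$\mathbb{Z}^n\rtimes S_n\leq \GL_{n+1}(\mathbb{Z})$. For large $T$, it cannot be
covered by $2^{O(n)}$ cosets of a finite-by-soluble group.

\section{Background and preliminaries}
\subsection{General notation}
We write $A^m$ for the set of products of $m$ elements of $A$, and
$x^g=g^{-1}xg$. We put $k=\log K$ and $\eta=10^{-6}$. The image of $A$ in a
quotient is again denoted by $A$. Implied constants depend only on $d$ and on the
implied constants in the hypotheses of the statement at hand. No statement will
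be applied to its own output more than $O(1)$ times.

The Shannon entropy of a measure or a random variable is denoted by $\HH$, the
total variation distance by $\|\mu-\nu\|$, and the uniform measure on $L$ by
$u_L$. We use Shearer's inequality \cite{CGFS} in the following form: if a random
set $V$ contains each element of $V_0$ with probability at least $\delta$, then
$\delta\,\HH((Y_b)_{b\in V_0})\leq\EE_V\HH((Y_b)_{b\in V})$.

\subsection{Approximate groups}
Ruzsa's covering lemma says that $E$ is covered by $|EF|/|F|$ left translates of
$FF^{-1}$. The following facts are equally standard, and will often be used
without comment.

\begin{lem}\label{lem:basic}
Let $A$ be a $K$-approximate subgroup that meets exactly $n$ left cosets of a
subgroup $L$. Let $m\geq2$. Then $A^m\cap L$ is covered by $K^{m-1}$ translates
of the $K^3$-approximate subgroup $A^2\cap L$, and
\[|A|\leq n|A^2\cap L|\leq K^2|A|.\]
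If $Y$ is uniform on $A$, then $\log n-2k\leq\HH(YL)\leq\log n$.
\end{lem}
\begin{proof}
The intersection of a left translate of $A$ with a left coset of $L$ lies in a
translate of $A^2\cap L$. Also, $A^3$ contains $n$ disjoint translates of
$A^2\cap L$. All the claims follow.
\end{proof}

We say that $A$ \emph{fills} a finite subgroup $L$ if
$|A^2\cap L|\geq K^{-O(1)}|L|$. By Ruzsa's lemma, this is the same as $L$ being
covered by $K^{O(1)}$ translates of $A$. Hence filling passes to subgroups and to
homomorphic images. If $Q\leq L$ is normal and $A$ fills $Q$ and $L/Q$, then $A$
fills $L$. In particular, a product of two filled normal subgroups is filled.

\begin{thm}[{\cite[Thm.\ 4.6]{Tao}}]\label{thm:tao}
If $|E^{-1}E|\leq K|E|$, then $E$ is covered by $K^{O(1)}$ right translates of a
$K^{O(1)}$-approximate subgroup of size at most $K^{O(1)}|E|$.
\end{thm}

\begin{thm}[\cite{EMPS}]\label{thm:field}
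Let $F$ be a field and $B\subset\GL_d(F)$ a $K$-approximate subgroup. Then $B$ is
covered by $K^{O(1)}$ cosets of a group $E\leq\langle B\rangle$ having a normal
subgroup $E_0\subset B^{O(1)}$ with $E/E_0$ nilpotent.
\end{thm}

\subsection{Finite groups}\label{subs:finite}
By Larsen and Pink \cite[Thm.\ 0.2]{LP}, a subgroup $G$ of $\GL_d(F)$, with $F$
finite of characteristic $p$, has normal subgroups $G_3\leq G_2\leq G_1$ as
follows: $[G:G_1]=O(1)$, the group $G_1/G_2$ is a product of simple groups of Lie
type, $G_2/G_3$ is abelian, and $G_3$ is a $p$-group. The number and the ranks of
the simple factors are $O(1)$, and $G_3$, being unipotent, has class less than $d$.

Call a non-abelian simple group $T$ \emph{admissible} if it has order $O(1)$ or
is of Lie type and rank $O(1)$. It is then linear of degree $O(1)$. We need four
further facts.
\begin{itemize}
\item[(F1)] If all simple quotients of a finite group $N$ are isomorphic to an
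admissible $T$, then every non-trivial irreducible complex representation of $N$
has dimension at least $|T|^c$, where $c>0$ depends only on $d$
(\cite{LS}, \cite{FT}, \cite{KL}). The index of every proper subgroup of $N$
obeys the same bound.
\item[(F2)] If all non-trivial irreducible representations of $N$ have dimension
at least $q$, then any three subsets of density greater than $q^{-1/3}$ have
product $N$ (\cite{Go}, \cite{NP}).
\item[(F3)] If $T$ is admissible and $\mathcal{C}\neq\{1\}$ is a conjugacy class
of $T$, then $\mathcal{C}^{m}=T$ for some $m=O(1)$ \cite{LSh}.
\item[(F4)] If a map $f$ between finite groups satisfies $f(uv)=f(u)f(v)$ for all
but a proportion $\delta\leq1/100$ of pairs, then $f$ agrees with a homomorphism
on all but a proportion $O(\delta)$ of its domain \cite{BCLR}.
\end{itemize}

\subsection{Random sets}
The next lemma is a weighted form of a known bound for intersecting families;
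cf.\ Talagrand's control by several points \cite[\S3]{Tal}.

\begin{lem}\label{lem:two}
Let $W$ be a random subset of a finite set, containing each $i$ independently
with probability $\theta_i\leq1/3$. Let $\mathcal{F}_1,\mathcal{F}_2$ be
non-empty families of subsets. Then there are $W_1\in\mathcal{F}_1$ and
$W_2\in\mathcal{F}_2$ with
\[\prod_{i\in W_1\cap W_2}\theta_i\geq
\PP(W\in\mathcal{F}_1)\,\PP(W\in\mathcal{F}_2).\]
\end{lem}
\begin{proof}
By induction on the size of the set, it is enough to show that
\[((1-\theta)a_0+\theta a_1)((1-\theta)b_0+\theta b_1)\leq
\max(a_0b_0,\,a_0b_1,\,a_1b_0,\,\theta a_1b_1)\]
for $a_i,b_i\geq0$. This is clear if $a_1\leq a_0$ or $b_1\leq b_0$. Otherwise,
normalize $a_1=b_1=1$ and put $t=\max(a_0,b_0,\theta)$. We need
$(\theta+(1-\theta)t)^2\leq t$ for $\theta\leq t\leq1$. This holds at both ends
of the interval, since $\theta(2-\theta)^2\leq1$, and so throughout by convexity.
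\end{proof}

\section{Entropy and growth}\label{sec:entropy}
The results of this section hold in all finite groups.

\subsection{Escaping from subgroups}
If $A$ is almost confined to a subgroup, the few elements outside it cause growth.
Restricting to a coset removes that growth at little cost.

\begin{proof}[Proof of part (a) of the key proposition]
Given $L\leq\Gamma$ and $x,y\in A$, let $Y$ and $Z$ be independent and uniform on
$x^{-1}A\cap L$ and $Ay^{-1}\cap L$. Choose $L,x,y$ to minimize
\[\tau=2\HH(YZ)-\tfrac32(\HH(Y)+\HH(Z)),\]
with $L$ as small as possible. The choice $L=\Gamma$ shows that
$\tau\leq2k-\log|A|$. Since $\tau\geq-\frac12(\HH(Y)+\HH(Z))$, we get
$\HH(Y)\geq\log|A|-4k$, and so $|A^2\cap L|\geq K^{-4}|A|$.

Let $X$ be $Y$ or $Z$ with equal probability. Suppose that
$\PP(X\in L')\geq199/200$ for a proper subgroup $L'$ of $L$. Then
$\alpha=\PP(Y\notin L')$ and $\beta=\PP(Z\notin L')$ are at most $1/100$. Put
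$\xi=YL'$, $\zeta=Z^{-1}L'$, $g=YZ$ and $a=\HH(\xi)+\HH(\zeta)$. Conditioning on
$(\xi,\zeta)$ and translating gives a competing pair for $L'$, which has a larger
value of $\tau$. Averaging, we obtain $2(\HH(g)-\HH(g|\xi,\zeta))<\frac32a$, that is,
\begin{equation}\label{eq:quarter}
\HH(\xi,\zeta\,|\,g)>a/4 .
\end{equation}

Let $\omega$ record which of $Y,Z$ lie outside $L'$. Since $g\zeta=\xi$, the pair
$(g,\omega)$ determines $(\xi,\zeta)$ unless both do. Hence
\[\HH(\xi,\zeta\,|\,g,\omega)\leq\alpha\beta\,\HH(\xi\,|\,Y\notin L')
\leq\beta\,\HH(\xi)\leq a/100.\]
If at most one of $Y,Z$ lies outside $L'$, then $g$ tells us whether one does.
Therefore
\[\HH(\omega|g)\leq2\alpha\beta\log\frac1{\alpha\beta}+(\alpha+\beta)\log2
\leq\Big(\frac1{50}+\frac{\log2}{\log100}\Big)a,\]
because $a\geq\alpha\log\frac1\alpha+\beta\log\frac1\beta$. The two bounds add up
to at most $a/5$, contradicting (\ref{eq:quarter}).
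\end{proof}

\subsection{One fibre}
\begin{lem}\label{lem:fibre}
There are absolute constants $\epsilon_0,C_0>0$ with the following property. Let
$p,p'$ be probability measures on a finite group, with
$\HH(p*p')\leq\min(\HH(p),\HH(p'))+\kappa$. Put $\lambda=1$ if
$\kappa\leq\epsilon_0$, and $\lambda=e^{C_0\kappa}\geq2$ otherwise. Then there is
a $\lambda$-approximate subgroup $B$ such that:
\begin{enumerate}
\item if $\HH(p*\nu)\leq\HH(p)+\kappa$, then $\nu$ gives mass at least $0.9$ to a
union of at most $\lambda$ right translates of $B$;
\item if, in addition, $\HH(p*\nu)\leq\HH(\nu)+\kappa$, then every set of
$\nu$-mass at least $0.8$ has more than $|B|/2\lambda$ elements;
\item $\HH(\phi p)=\log|\phi(B)|+O(1+\kappa)$ for every homomorphism $\phi$.
\end{enumerate}
\end{lem}
Note that $B$ is a subgroup when $\lambda=1$.
\begin{proof}
Let $\nu$ be as in (a), and let $Y,Z$ be independent with laws $p,\nu$. Put
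$r=p*\nu$ and $h=\HH(p)$. The variable $\log(p(Y)/r(YZ))$ has mean at most
$\kappa$, and its negative part has mean at most $\EE\,r(YZ)/p(Y)\leq1$. So its
absolute value has mean at most $\kappa+2$. For $\nu$ as in (b), and in particular
for $\nu=p'$, the same holds with $\nu(Z)$ in place of $p(Y)$. Since $Y$ and $Z$
are independent, we deduce that
\begin{equation}\label{eq:flat}
\EE|\log p(Y)+h|,\quad\EE|\log r(YZ)+h|,\quad\EE|\log\nu(Z)+h|
\quad\text{are }O(1+\kappa),
\end{equation}
the last of these under the hypothesis of (b).

Suppose that $\kappa>\epsilon_0$. Let $E$ be the set where
$p\leq e^{-h+C\kappa}$, and $F_\nu$ the set where $r\geq e^{-h-C\kappa}$. For $C$
large, (\ref{eq:flat}) shows that
\[D_\nu=\{z:\PP(Y\in E,\ Yz\in F_\nu)\geq0.9\}\]
has $\nu$-mass at least $0.9$. If $z\in D_{p'}$ and $z'\in D_\nu$, then
$z^{-1}z'=(yz)^{-1}(yz')$ has at least $0.8\,e^{h-C\kappa}$ representations in
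$F_{p'}^{-1}F_\nu$. Hence $|D_{p'}^{-1}D_\nu|\leq e^{h+O(\kappa)}$, while
$|D_{p'}|\geq e^{h-O(\kappa)}$ by (\ref{eq:flat}). Theorem \ref{thm:tao} gives $B$
with $|B|=e^{h+O(\kappa)}$, and a set $D_0=D_{p'}\cap Bt$ of size
$e^{h+O(\kappa)}$. By Ruzsa's lemma, $D_\nu$ is covered by $e^{O(\kappa)}$ right
translates of $D_0D_0^{-1}\subset B^2$. This proves (a), and (b) follows from
(\ref{eq:flat}).

Suppose that $\kappa\leq\epsilon_0$. We write $\approx$ for a distance, and
``most'' for a probability, tending to $0$ and to $1$ respectively as
$\epsilon_0\to0$. Now $\HH(r)-\HH(p)$ is the mean over $z\sim\nu$ of the relative
entropy of $pz$ with respect to $r$. By Pinsker's inequality, $pz\approx r$ for
most $z$. In case (b), we also have $y\nu\approx r$ for most $y\sim p$. Fix such
$y_0,z_0$ for $\nu=p'$, and put $p_1=p'z_0^{-1}$. Then $p\approx y_0p_1$, and
$p_1g\approx p_1$ for all $g$ in a set $\Sigma$ carrying most of $p_1$.

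Let $B=\{g:\|p_1g-p_1\|\leq1/2\}$. If $g\in B$, then $\Sigma g$ meets $\Sigma$,
and so $p_1g\approx p_1$. Hence $B$ is a subgroup, and
$p_1\approx p_1*u_B\approx u_B$. The relation $pz\approx pz'$ now forces $Bz=Bz'$,
which gives (a). In case (b), $\nu\approx y^{-1}pz$ is nearly uniform on a set of
size $|B|$, and the claim follows.

It remains to prove (c). The difference $\HH(p*\nu)-\HH(p)$ is the mutual
information of $Z$ and $YZ$. Hence
\begin{equation}\label{eq:data}
0\leq\HH(\phi p*\phi\nu)-\HH(\phi p)\leq\HH(p*\nu)-\HH(p),
\end{equation}
and likewise for $\HH(p*\nu)-\HH(\nu)$. Thus (\ref{eq:flat}) applies to $\phi p$
and $\phi p'$. By (a), $\phi p'$ gives mass at least $0.9$ to a set of at most
$\lambda|\phi(B)|$ points. A fibre of $\phi$ meets a translate of $B$ in at most
$\lambda^2|B|/|\phi(B)|$ points. So, by (a) and (b), a set of $\phi p'$-mass at
least $0.9$ has at least $|\phi(B)|/2\lambda^4$ points. Together with
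(\ref{eq:flat}), these two facts give (c).
\end{proof}

\subsection{Many fibres}
However long a normal series may be, only $O(k)$ of its steps can show appreciable
growth.

\begin{prop}\label{prop:chain}
Let $A$ be a $K$-approximate subgroup of a finite group $G$, and let
$P_0\leq\dotsb\leq P_n\leq J$ be normal subgroups of $G$. Let $Y$ be uniform on
$A^2\cap J$. Let $R$ be a random element of $A^{O(1)}$, and $Z$ a random element
of $A^{O(1)}\cap J$. One can delete some of $P_1,\dotsc,P_{n-1}$, leaving a series
with $O(k)$ factors, and attach to each factor $M=P'/P$ a number $\lambda$ and a
$\lambda$-approximate subgroup $B\subset M$, so that the following hold.
\begin{enumerate}
\item $\sum_M\log\lambda=O(k)$. Either $\lambda=1$, or $\lambda\geq2$ and $M$ is
a factor of the original series.
\item For every normal subgroup $Q$ of $G$,
\[\HH(YPQ\,|\,YP')=\log|B\bmod PQ|+O(1+\log\lambda).\]
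\item With probability at least $1-\eta$, we have
$|B^2\cap(B^2)^R|>|B|/2\lambda^3$.
\item With probability at least $1-\eta$, the law of $YP$ given $YP'$ satisfies
the conclusions of Lemma \ref{lem:fibre}(a) and (b).
\item Let $\Theta$ be any random variable that determines $ZP'$. With probability
at least $1-\eta$, the law of $ZP$ given $\Theta$ satisfies the conclusion of
Lemma \ref{lem:fibre}(a).
\end{enumerate}
\end{prop}
We call an element \emph{good} for $B$ if it satisfies the inequality in (c).
When $\lambda=1$, a good element normalizes $B$. In general, if $x$ is good, then
$B$ and $B^x$ are \emph{commensurate}: by Ruzsa's lemma, each is covered by
$\lambda^{O(1)}$ translates of the other.
\begin{proof}
Let $Y'$ be a copy of $Y$, and take $Y,Y',R,Z$ independent. Put $Z_1=Y'$,
$Z_2=(Y')^R$ and $Z_3=Z$. For terms $P\leq P'$ of the series, define
\[\kappa(P,P')=\sum_{i=1}^3\big(\HH(YZ_iP\,|\,YZ_iP')-\HH(YP\,|\,YP')\big).\]
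Each summand is non-negative, as one sees by conditioning on $Z_i$. By the chain
rule, $\kappa$ is additive along the series. Its total is at most
$\sum_i(\HH(YZ_i)-\HH(Y))=O(k)$. Merge consecutive factors greedily for as long as
$\kappa$ stays at most $\eta\epsilon_0/2$. Any two consecutive factors that remain
have total greater than $\eta\epsilon_0/2$, so there are $O(k)$ of them.

Fix one such factor, and write $\kappa=\kappa(P,P')$. Consider the random measures
$p$, $\nu_1$ and $\nu_3$ given by the laws of $YP$, $Y'P$ and $ZP$ conditioned on
their cosets modulo $P'$. Put $\nu_2=\nu_1^R$. Then
$\EE\HH(p*\nu_i)\leq\HH(YZ_iP\,|\,YZ_iP')$. Hence the five non-negative quantities
\[\HH(p*\nu_i)-\HH(p)\quad(i=1,2,3),\qquad\HH(p*\nu_i)-\HH(\nu_i)\quad(i=1,2)\]
have total mean at most $2\kappa$. Fix a value of $p$ for which this remains true.
With probability at least $1-\eta$, all five are at most $2\kappa/\eta$. After
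translating the measures into $M$, apply Lemma \ref{lem:fibre} with the parameter
$2\kappa/\eta$, taking for $p'$ a suitable value of $\nu_1$.

This gives (a) and (d). It also gives (e), since conditioning $\nu_3$ further can
only decrease $\EE\HH(p*\nu_3)$. Part (b) follows from Lemma \ref{lem:fibre}(c),
because $\EE|\HH(\phi p)-\HH(\phi\nu_1)|\leq2\kappa$ by (\ref{eq:data}).

For (c), note that $\nu_2$ gives mass at least $0.9$ both to $\lambda$ translates
of $B$ and to $\lambda$ translates of $B^R$. By Lemma \ref{lem:fibre}(b), some
$E=Bt\cap B^Rt'$ has more than $|B|/2\lambda^3$ elements. Finally,
$EE^{-1}\subset B^2\cap(B^2)^R$.
\end{proof}

\section{Semisimple layers}\label{sec:simple}
Here and in \S\ref{sec:abelian}, $\Gamma$ and $A$ are as in part (b) of the key
proposition, and $X$ is a random element witnessing that $A$ is diffuse. Thus any
set containing $X$ with probability at least $199/200$ generates $\Gamma$. We will
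see that each semisimple layer of $\Gamma$ splits into a part that $A$ fills and a
part on which $A$ hardly acts.

\subsection{Blocks}
By \S\ref{subs:finite}, the image of $\Gamma$ in each $\GL_d(F_i)$ has a normal
series of bounded length whose factors are abelian or products of admissible
groups. Inserting trivial factors, we may assume that all these series have the
same length $\ell$ and the same pattern of types. Intersecting their preimages
gives a normal series
\[\Gamma=\Gamma_0\geq\Gamma_1\geq\dotsb\geq\Gamma_\ell=1.\]
Each \emph{layer} $\Gamma_j/\Gamma_{j+1}$ is either abelian or a subdirect product
of admissible groups. In the second case it is a direct product of such groups,
and we call it \emph{semisimple}. It is then the direct product of some minimal
normal subgroups $S_b$ of $\Gamma/\Gamma_{j+1}$. We call the indices $b$, taken
over all layers, \emph{blocks}.

Let $C_b$ be the centralizer of $S_b$ in $\Gamma$, and let
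$\phi_b:\Gamma\to G_b=\Gamma/C_b$ be the quotient map. We regard $S_b$ as a
subgroup of $G_b$. It is the only minimal normal subgroup of $G_b$, and its
centralizer there is trivial.

\begin{lem}\label{lem:blocks}
\begin{enumerate}
\item Distinct blocks have distinct centralizers.
\item $S_b$ is a product of $O(1)$ copies of an admissible group, and
$[G_b:S_b]=O(1)$. In particular, $G_b$ is linear of degree $O(1)$.
\item There is a smallest normal subgroup $N_b$ of $\Gamma$ not contained in
$C_b$. It is perfect, and its non-trivial irreducible representations have
dimension at least $q_b=|S_b|^c$, where $c>0$ depends only on $d$.
\item Each coordinate $\Gamma\to\GL_d(F_i)$ is non-trivial on at most $r=O(1)$ of
the groups $N_b$.
\item If $N$ is normal in $\Gamma$, then $N^{(\ell)}$ lies in the product of those
$N_b$ that are contained in $N$.
\end{enumerate}
\end{lem}
\begin{proof}
If $b\neq b'$ and $b$ lies in the layer of $b'$ or below it, then $S_b$
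centralizes $S_{b'}$ but not itself. This gives (a).

A normal subgroup fails to lie in $C_b$ exactly when its image in $G_b$ contains
$S_b$. This property is preserved by commutators, and hence by intersections. So
$N_b$ exists and is perfect. For the same reason, the kernel of some coordinate
lies in $C_b$, and (b) follows from \S\ref{subs:finite}.

The group $N_b$ lies in the preimage of $S_b$ in $\Gamma_j$ and maps onto $S_b$.
All its proper $\Gamma$-invariant subgroups lie in $C_b$. So the intersection of
its maximal normal subgroups is $N_b\cap C_b$, and (F1) gives the rest of (c).

If a coordinate is non-trivial on $N_b$, its kernel lies in $C_b$. Then $S_b$ is
one of the $O(1)$ non-abelian chief factors of the image, and (d) follows from (a).
In (e), the group $N$ and the stated product meet the semisimple layers in the same
blocks, so their quotient has only abelian layers.
\end{proof}

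For a set $V$ of blocks, write $N_V=\prod_{b\in V}N_b$ and
$C_V=\bigcap_{b\in V}C_b$. If $V$ lies in one layer, write
$S_V=\prod_{b\in V}S_b$. The \emph{weight} of $V$ is
$w(V)=\sum_{b\in V}\log|S_b|$.

\subsection{A single block}
This is the one place where we use the theory over fields.

\begin{lem}\label{lem:single}
Let $B\subset S_b$ be a $\lambda$-approximate subgroup, with $\lambda\geq2$.
Suppose that the elements good for $B$ generate $\Gamma$. Then either
$|B|\leq\lambda^{O(1)}$ or $|B|\geq\lambda^{-O(1)}|S_b|$.
\end{lem}
\begin{proof}
Embed $S=S_b$ in $\GL_n(F)$, with $n=O(1)$ and $F$ finite. Let $E$ and $E_0$ be
given by Theorem \ref{thm:field}.

Suppose first that $E$ has an abelian normal subgroup $E_1\neq1$. Then $E$ lies in
the normalizer $L$ of $C_S(E_1)$ in $S$. We have $L\neq S$, since normal subgroups
of $S$ have trivial centre. A centralizer in $S$ is the intersection of $S$ with a
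linear space of matrices, so its normalizer is defined by conditions linear in
$g\otimes g^{-1}$. Hence a chain of intersections of normalizers of centralizers
has length at most $n^4$.

While some good $x$ fails to normalize $L$, replace $L$ by $L\cap L^x$. Since $B$
and $B^x$ are commensurate, $B$ still meets only $\lambda^{O(1)}$ cosets of $L$.
After $O(1)$ steps, $L$ is $\Gamma$-invariant, and so trivial. Thus
$|B|\leq\lambda^{O(1)}$.

Otherwise, by \S\ref{subs:finite}, $E$ has a normal subgroup $\Sigma$ of index
$O(1)$ which is a product of $O(1)$ admissible groups. Being perfect, $\Sigma$ lies
in $E_0$. Let $\Sigma_0$ be the product of its factors of order greater than
$\lambda^C$, where $C$ is a large constant. If $\Sigma_0=1$, then
$|B|\leq\lambda^{O(1)}$.

If not, let $T$ be a factor of $\Sigma_0$ and let $x$ be good. Then
$T^x\subset(B^x)^{O(1)}$ meets $\lambda^{O(1)}$ cosets of $\Sigma_0$. By (F1),
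$T^x\leq\Sigma$, since $T^x$ meets only $\lambda^{O(1)}$ cosets of $\Sigma$ with
an exponent independent of $C$. It is too large to project non-trivially to the
small factors, so $T^x\leq\Sigma_0$. Hence $\Sigma_0$ is $\Gamma$-invariant, and
$S=\Sigma_0\subset B^{O(1)}$.
\end{proof}

\subsection{A single layer}
\begin{prop}\label{prop:split}
Let $J=\Gamma_j/\Gamma_{j+1}$ be a semisimple layer. There is a set $D$ of its
blocks such that, in $\Gamma/\Gamma_{j+1}$, the set $A$ fills $J/S_D$ and
$|A^2\cap S_D|\leq K^{O(1)}$.
\end{prop}
\begin{proof}
Apply Prop.\ \ref{prop:chain} with $R=X$ and $Z=1$ to a series from $1$ to $J$
that adds one block at a time. If $\lambda=1$, then $B$ is a $\Gamma$-invariant
subgroup, and so a product of blocks. Call these blocks free. If $\lambda\geq2$,
then $M$ is a single block. Call it free if the second alternative of Lemma
\ref{lem:single} holds. Let $D$ consist of the blocks that are not free.

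Summing (b) with $Q=1$ gives $\HH(Y)\leq\log|J/S_D|+O(k)$. With $Q=S_D$, it gives
\[\HH(YQ)\geq\sum_M\HH(YPQ\,|\,YP')\geq\log|J/S_D|-O(k).\]
Both claims now follow from Lemma \ref{lem:basic}.
\end{proof}

In a semisimple group, filling can be improved to containment. The induction
below is modelled on Pajor's proof of the Sauer--Shelah lemma \cite{Pa}.

\begin{lem}\label{lem:exact}
Suppose that a $K$-approximate subgroup $A$ fills a product
$T_I=\prod_{i\in I}T_i$ of admissible groups. Then $A^{O(1)}$ contains
$T_{I\setminus W}$ for some $W$ with $|T_W|\leq K^{O(1)}$.
\end{lem}
\begin{proof}
Put $\theta_i=\min(1/3,|T_i|^{-c'})$, with $c'>0$ small. There is $m=O(1)$ such
that any $m$ subsets of $T_i$ of density greater than $\theta_i$ have product
$T_i$. For $\theta_i<1/3$, this is (F2). Otherwise $|T_i|=O(1)$. A set of density
greater than $1/3$ then lies in no coset of a proper subgroup, and so enlarges
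every non-empty proper subset that it multiplies.

Order $I$. We define recursively when $E\subset T_I$ \emph{branches outside} $W$.
If $I$ is empty, we require that $E\neq\emptyset$. Otherwise, let $i$ be the first
index, and consider the $|T_i|$ sections of $E$ above the points of $T_i$. If
$i\in W$, at least one section must branch outside $W$. If $i\notin W$, more than
$\theta_i|T_i|$ of them must. By induction, a product of $m$ sets that branch
outside $W$ projects onto $T_{I\setminus W}$.

Let $W$ be random as in Lemma \ref{lem:two}. Then $E$ branches outside $W$ with
probability at least $|E|/|T_I|$. This too follows by induction, from the inequality
$\theta\,1_{t>0}+(1-\theta)\,1_{t>\theta}\geq t$ for $0\leq t\leq1$. Take
$E=A^2\cap T_I$. Lemma \ref{lem:two} gives $W_1,W_2$ with
$|T_{W_1\cap W_2}|\leq K^{O(1)}$ such that $E^m$ projects onto $T_{I'}$ for both
$I'=I\setminus W_1$ and $I'=I\setminus W_2$.

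Fix either $I'$. Since $A$ fills $T_{I'}$, we may apply Lemma \ref{lem:two}, now
with $\theta_i=1/|T_i|$, to the sets $\{i\in I':z_i=1\}$ for $z\in A^2\cap T_{I'}$.
We obtain two such elements $z$ whose supports cover $I'$, apart from factors of
total order $K^{O(1)}$. The whole $T_{I'}$-conjugacy class of each lies in
$A^{O(1)}$. By (F3), so does the product of the $T_i$ over its support.
Multiplying the four subproducts thus obtained proves the lemma.
\end{proof}

\subsection{Growth and centralizers}\label{subs:central}
Fix a semisimple layer, and let $D$ be as in Prop.\ \ref{prop:split}. Call a set
$V$ of blocks \emph{negligible} if $A$ meets $K^{O(1)}$ cosets of $C_V$. Our aim
is to show that $D$ is negligible.

A union of $O(1)$ negligible sets is negligible. Moreover, by Lemma
\ref{lem:basic} and Shearer's inequality:
\begin{itemize}
\item[($*$)] if a random set is always negligible, with a uniform exponent, and
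$\delta>0$ is a constant, then the blocks that lie in it with probability at least
$\delta$ form a negligible set.
\end{itemize}
For $z\in\Gamma$, put $\supp z=\{b\in D:\phi_b(z)\neq1\}$. Define random sets by
$E_0(z)=\{z\}$ and $E_{t+1}(z)=E_t(z)\cup E_t(z)^{X_t}$, where the $X_t$ are
independent copies of $X$.

\begin{lem}\label{lem:escape}
There is $t=O(1)$ such that, for all $z$ and all $b\in\supp z$, the centralizer of
$\phi_b(E_t(z))$ in $G_b$ is trivial with probability at least $1/2$.
\end{lem}
\begin{proof}
The centralizer never contains $S_b$. So, for as long as it is non-trivial, it is
not normal, and the next step makes it smaller with probability at least $1/200$.
Chains of centralizers in $G_b$ have length $O(1)$, since $G_b$ is linear of
bounded degree.
\end{proof}

Write $E(z)=E_t(z)$ for this value of $t$.

\begin{lem}\label{lem:equiv}
For a normal subgroup $J$ of $\Gamma$, the following are equivalent.
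\begin{enumerate}
\item $A^2\cap J$ meets $K^{O(1)}$ cosets of $C_D$.
\item For each fixed $m$, every $z\in A^m\cap J$ has negligible support.
\end{enumerate}
\end{lem}
\begin{proof}
Assume (a). The $A$-conjugates of the $O(1)$ elements of $E(z)$ lie in
$A^{O(1)}\cap J$, and so take $K^{O(1)}$ values modulo $C_D$. Hence $A$ meets
$K^{O(1)}$ cosets of the centralizer of $E(z)$ modulo $C_D$. It follows that the
$b\in D$ for which $\phi_b(E(z))$ has trivial centralizer form a negligible set.
Now (b) follows from Lemma \ref{lem:escape} and ($*$).

Assume (b). Let $Y$ be uniform on $A^2\cap J$, and let
\[D'=\{b\in D:\PP(\phi_b(Y)\neq1)\leq1/100\}.\]
By ($*$), $D\setminus D'$ is negligible. So it is enough to show that
$\HH(YC_{D'})=O(k)$. Apply Prop.\ \ref{prop:chain}, with $R=Z=1$, to the series
obtained by intersecting $J$ with the groups $C_b$, $b\in D'$, one at a time. By
(a) and (b) of that proposition, it suffices to show that $|B|\leq2\lambda$ for
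each factor $M=P'/P$.

Suppose not. If $\lambda\geq2$, let $b$ be the block that defines $M$; then
$\phi_b$ is injective on each coset of $M$. If $\lambda=1$, choose $b\in D'$ such
that $P\leq C_b$ and $\phi_b(B)\neq1$. In both cases, some conditional law of $YP$
satisfies Prop.\ \ref{prop:chain}(d) and gives mass at least $0.9$ to
$\ker\phi_b$. In the first case it has an atom of mass at least $0.9$. In the
second it gives mass at least $0.8$ to at most half of a coset of $B$. Either way,
(d) is contradicted.
\end{proof}

\begin{prop}\label{prop:negl}
The set $D$ is negligible.
\end{prop}
\begin{proof}
The conditions of Lemma \ref{lem:equiv} hold for the preimage of $S_D$ in
$\Gamma$, by Prop.\ \ref{prop:split}. We must show that they hold for $\Gamma$.
By Prop.\ \ref{prop:split} and Lemma \ref{lem:exact}, these two groups are joined
by a normal series of length $O(1)$ in which each factor $J'/J$ is of one of the
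three kinds below. (In applying Lemma \ref{lem:exact}, we discard a whole block if
one of its simple factors is discarded.) We show that the conditions pass from $J$
to $J'$.

\emph{First kind: $A^2\cap J'$ meets $K^{O(1)}$ cosets of $J$.} Then (a) passes at
once.

\emph{Second kind: $J'/J$ is abelian.} Let $z\in A^m\cap J'$. The commutators
$[z,e]$, $e\in E(z)$, lie in $A^{O(1)}\cap J$, so the union of their supports is
negligible. By Lemma \ref{lem:escape}, this union contains each $b\in\supp z$ with
probability at least $1/2$. Now apply ($*$).

\emph{Third kind: $Q=J'/J$ is a product of blocks outside $D$, and there is a
section $s:Q\to A^{O(1)}\cap J'$.} Let $z\in A^m\cap J'$ have image $\bar z$ in
$Q$. Let $u,v$ be uniform in $Q$, with $u,v,X$ independent. The elements
\[s(u)s(v)s(uv)^{-1},\qquad z\,s(u)s(\bar zu)^{-1},\qquad s(u)^Xs(u^X)^{-1}\]
lie in $A^{O(1)}\cap J$. Let $\delta>0$ be a small constant. By ($*$), for all
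$b\in D$ outside a negligible set, $\phi_b$ kills all three with probability at
least $1-\delta$. Fix such a $b$.

By (F4), $\phi_b\circ s$ agrees with a homomorphism $\rho:Q\to G_b$ outside a
proportion $O(\delta)$ of $Q$. The second element shows that
$\phi_b(z)=\rho(\bar z)$. The third shows that, for $x$ in a set containing $X$
with probability $1-O(\delta)$, we have $\rho(u^x)=\rho(u)^{\phi_b(x)}$ for more
than half of all $u$, and hence for all $u$. These $x$ generate $\Gamma$, so
$\rho$ is $\Gamma$-equivariant.

If $\rho$ were non-trivial, it would map some block of $Q$ isomorphically and
equivariantly onto $S_b$, contrary to Lemma \ref{lem:blocks}(a). Thus
$\phi_b(z)=1$, and $\supp z$ is negligible.
\end{proof}

\section{Abelian layers}\label{sec:abelian}
We now wish to show that $A$ fills $N_U$ for a large set $U$ of blocks. An abelian
layer may contain a given irreducible module any number of times, and we make no
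attempt to describe its approximate subgroups. Instead, we discard the blocks at
which there is growth. Their total weight will be $O(k)$. We keep the names $N_b$
and $N_U$ for the images of these groups in quotients of $\Gamma$.

\subsection{Fourier analysis on $N_U$}
For an irreducible representation $\pi$ of $N_U$, let
$\supp\pi=\{b\in U:\pi(N_b)\neq1\}$. We will use the fact that
\begin{equation}\label{eq:three}
[M,N]=[[M,N],N]
\end{equation}
whenever $M,N$ are normal and $N$ is perfect. This follows from the three
subgroups lemma.

\begin{lem}\label{lem:dim}
We have $w(\supp\pi)=O(\log\dim\pi)$.
\end{lem}
\begin{proof}
For $V\subset U$, let $\cE_V$ be the commutant of $\pi(N_V)$. We claim that either
$\cE_{V\cup\{b\}}=\cE_V$ or $\dim\cE_{V\cup\{b\}}\leq q_b^{-1}\dim\cE_V$.

By Clifford's theorem, the irreducible constituents $\theta$ of the restriction of
$\pi$ to $N_{V\cup\{b\}}$ are conjugate. So $e=\dim\End_{N_V}(\theta)$ does not
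depend on $\theta$, and $\dim\cE_V\geq e\dim\cE_{V\cup\{b\}}$. If $e>1$, then
$N_b$ acts non-trivially on $\End_{N_V}(\theta)$, and $e\geq q_b$. If $e=1$, each
space $\Hom_{N_V}(\theta,\theta')$ has dimension at most $1$. The perfect group
$N_b$ then acts trivially on $\cE_V$. This proves the claim.

We may therefore choose, greedily, disjoint sets $W_1,\dotsc,W_{r+1}\subset U$ of
weight $O(\log\dim\pi)$ such that
$\cE_{W_t}=\cE_{U\setminus(W_1\cup\dotsb\cup W_{t-1})}$. Let $b\in U$ lie in none
of them. Put $W_{r+2}=\{b\}$, $M_{r+2}=N_b$, and $M_t=[M_{t+1},N_{W_t}]$ for
$t\leq r+1$. By Lemma \ref{lem:blocks}(d), $M_1=1$.

Suppose that $\pi(M_t)=1$. Then $\pi(M_{t+1})\subset\cE_{W_t}\subset\cE_{W_{t+1}}$.
By (\ref{eq:three}), $M_{t+1}=[M_{t+1},N_{W_{t+1}}]$, and so $\pi(M_{t+1})=1$. By
induction, $\pi(N_b)=1$.
\end{proof}

For a non-zero function $f$ on a finite group, let $\sigma_f(\pi)$ be the
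proportion of $|f|_2^2$ carried by the $\pi$-isotypic component of $f$. Thus
$\sigma_f$ is a probability measure.

\begin{lem}\label{lem:periods}
Suppose that $A$ fills $N_U$ in some quotient of $\Gamma$. Then there is a
probability measure $\mu$ on $A^4\cap N_U$ such that, for all $b\in U$ outside a
set of weight $O(k)$ and all $n\in N_b$, both $\|n\mu-\mu\|$ and $\|\mu n-\mu\|$
are at most $\eta$.
\end{lem}
\begin{proof}
Normalize norms and convolutions by the uniform probability measure on $N_U$. Let
$\alpha\geq K^{-O(1)}$ be the density of $A^2\cap N_U$, let $f$ be $\alpha^{-1}$
times its indicator function, and let $g=f*f$. By Parseval's identity,
$\|\pi(f)\|_{\rm op}^2\leq(\alpha\dim\pi)^{-1}$. Since $|g|_2\geq1$, it follows
that $\sum_\pi\sigma_g(\pi)\dim\pi\leq\alpha^{-2}$.

By Jensen's inequality and Lemma \ref{lem:dim}, the $\sigma_g$-mean of
$w(\supp\pi)$ is $O(k)$. So, for $b$ outside a set of weight $O(k)$, we have
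$\sigma_g(b\in\supp\pi)\leq\eta^2/4$. Translation by an element of $N_b$, on
either side, then moves $g$ by at most $\eta|g|_2$. Take $\mu$ proportional to
$g^2$, and apply Cauchy's inequality.
\end{proof}

\begin{lem}\label{lem:centre}
Let $G$ be a quotient of $\Gamma$, and let $J$ be an abelian normal subgroup of
$G$ that commutes with $N_U$. If $A$ fills $N_UJ/J$, then $A$ fills
$N_{U\setminus W}$ for some $W$ of weight $O(k)$.
\end{lem}
\begin{proof}
Let $\nu$ be the law of the commutator of two independent uniform elements of
$N_U$. Such a commutator depends only on the two elements modulo $J$. Hence
$\nu(A^8)\geq K^{-O(1)}$. If $f$ is the indicator function of $A^{10}\cap N_U$, it
follows that $\langle\nu*f,f\rangle\geq K^{-O(1)}|f|_2^2$.

By Frobenius's formula, $\nu$ acts in $\pi$ as the scalar $(\dim\pi)^{-2}$. So,
with $\sigma_f$-probability $K^{-O(1)}$, we have $\dim\pi\leq K^{O(1)}$, and then
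$w(\supp\pi)=O(k)$.

Let $W\subset U$ contain each $b$ independently with probability $1/|S_b|$. Then
$\EE\,\sigma_f(\supp\pi\subset W)\geq K^{-O(1)}$. On the other hand,
\[\sigma_f(\supp\pi\subset W)=\frac{|f*u_{N_{U\setminus W}}|_2^2}{|f|_2^2}
\leq\frac{|A^{20}\cap N_{U\setminus W}|}{|N_{U\setminus W}|}.\]
Thus $A$ fills $N_{U\setminus W}$ with probability $K^{-O(1)}$. Lemma
\ref{lem:two} gives two such sets $W_1,W_2$ with $w(W_1\cap W_2)=O(k)$. Then $A$
fills $N_{U\setminus W_1}N_{U\setminus W_2}=N_{U\setminus(W_1\cap W_2)}$.
\end{proof}

\subsection{Passing through a layer}
\begin{prop}\label{prop:lift}
Let $G$ be a quotient of $\Gamma$, and let $J$ be an abelian normal subgroup of
$G$. Suppose that $A$ fills $N_UJ/J$. Then there are disjoint sets $U',W\subset U$,
with $w(U\setminus U')=O(k)$, such that $A$ fills $N_{U'}Q/Q$, where $Q=[J,N_W]$.
\end{prop}
\begin{proof}
\emph{Step 1: the series.} Write $J$ additively, as a module for $\bar G=G/J$.
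Let $\mu$ be the measure on $\bar G$ given by Lemma \ref{lem:periods}, and remove
the exceptional blocks of that lemma from $U$. Let $s:\bar G\to G$ be a section
that chooses lifts of least length with respect to $A$. Let $u_1,u_2,u_3$ have law
$\mu$, independently of each other and of $X$. Put
\[\Delta=s(u_1)\,X\,s(u_2)^{-1}\,s(u_1Xu_2^{-1})^{-1}\in A^{O(1)}\cap J.\]
Consider a series from $0$ to $[J,N_U]$ that adds one subgroup $[J,N_b]$ at a time.
Apply Prop.\ \ref{prop:chain} to it, with $Z=u_3\cdot\Delta$, and with $R$ equal
to $X$ or $s(u_1)$ with equal probability.

Let $c_1>0$ be a small constant. Let $W$ be the set of blocks $b$ that make up a
factor with $\lambda>|S_b|^{c_1}$. Then $w(W)=O(k)$. We will show that
\begin{equation}\label{eq:full}
|B|\geq\lambda^{-O(1)}|M|
\end{equation}
for every other factor $M=P'/P$. Fix such a factor and one of its blocks $b$, and
work modulo $P$. Let $N$ be the image of $N_b$ in $\bar G$. Note that
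$[J,N]\subset M$.

\emph{Step 2: an invariant subgroup.} We construct an $N$-invariant set
$B'\subset M$ such that
\[\cV=\{v\in J: nv-v\in6B'\text{ for all }n\in N\}\]
is a $\Gamma$-invariant subgroup with the following property:
\begin{itemize}
\item[($\dagger$)] if $nv$ lies in a fixed union of $\lambda$ translates of $B$
for a proportion at least $0.8$ of the $n\in N$, then $v\in\cV$.
\end{itemize}

If $\lambda=1$, then $B$ is a $\Gamma$-invariant subgroup, and we take $B'=B$. In
($\dagger$), the stabilizer in $N$ of $v+B$ has index less than $2$, as required.

Let $2\leq\lambda\leq|S_b|^{c_1}$. Each of $X$ and $u_1$ is good for $B$ with
probability at least $1-2\eta$. Given $n\in N$, we have $\|n\mu-\mu\|\leq\eta$, so
there is a $u$ such that $u$ and $nu$ are both good. Hence $nB$ is commensurate
with $B$, and $|2B\cap n(2B)|\geq\lambda^{-O(1)}|B|$.

Let $B_1$ be the set of points lying in $n(2B)$ for a proportion at least
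$\lambda^{-C}$ of the $n\in N$. It is symmetric and $N$-invariant. For a large
constant $C$, it has size at least $\lambda^{-O(1)}|B|$. Each point of $B+mB_1$
lies in $B+n_1(2B)+\dotsb+n_m(2B)$ for a proportion at least $\lambda^{-Cm}$ of the
tuples $(n_i)$. Hence $|B+mB_1|\leq\lambda^{O(m)}|B|$. Put $B'=2B_1$. By Ruzsa's
lemma, $B'$ is a $\lambda^{O(1)}$-approximate subgroup commensurate with $B$.

Suppose that $nv$ lies in one translate of $B'$ for a proportion greater than
$q_b^{-1/3}$ of the $n\in N$. Then the set $\{n:nv-v\in2B'\}$ also has density
greater than $q_b^{-1/3}$. By (F2), its cube is $N$, and so $v\in\cV$.

If $c_1$ is small enough, this criterion applies whenever most of the orbit $Nv$
lies in $\lambda^{O(1)}$ translates of $B'$. That proves ($\dagger$). It shows
that $\cV$ is a subgroup, because $N(v-v')\subset v-v'+12B'$ for $v,v'\in\cV$. It
also shows that $x\cV\subset\cV$ for good $x$, because
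$Nxv=xNv\subset xv+x(6B')$. So $\cV$ is $\Gamma$-invariant.

\emph{Step 3: $\cV$ contains $[J,N]$.} The variable $\Theta=(\Delta,Nu_3)$
determines $Z$ modulo $P'$. With probability at least $1-10\eta$, the law of $u_3$
given $\Theta$ is within $0.1$ of the uniform measure on its coset. By Prop.\
\ref{prop:chain}(e) and ($\dagger$), it follows that $u_3\cdot\Delta\in\cV$, and so
$\Delta\in\cV$, with probability at least $1-11\eta$. Hence $\Gamma$ is generated
by the elements $x$ for which $\PP(\Delta\in\cV\,|\,X=x)\geq0.99$.

Fix such an $x$ and an $n\in N$, and work in $G/\cV$. Replacing $(u_1,u_2)$ by
$(u_1n,u_2n^x)$ changes the law of the pair by at most $2\eta$, and leaves
$u_1xu_2^{-1}$ unchanged. So, with probability at least $0.97$,
\[s(u_1)^{-1}s(u_1n)=x\cdot s(u_2)^{-1}s(u_2n^x)\cdot x^{-1}.\]
The two sides are independent. Therefore the left side takes a single value
$\rho(n)$ with probability at least $0.97$, and $\rho(n^x)=\rho(n)^x$. The identity
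\[s(u)^{-1}s(unn')=s(u)^{-1}s(un)\cdot s(un)^{-1}s(unn'),\]
together with $\|\mu n-\mu\|\leq\eta$, shows that $\rho$ is a homomorphism.

Thus $\rho(N)$ is a normal subgroup of $G/\cV$ that maps isomorphically onto $N$.
It meets $J/\cV$ trivially, and so commutes with it. In other words,
$[J,N]\subset\cV$.

\emph{Step 4: proof of (\ref{eq:full}).} If $\lambda=1$, then (\ref{eq:three})
gives $[J,N]=[[J,N],N]\subset B$. This holds for every block of $M$, so $B=M$.

If $\lambda\geq2$, then $M=[J,N]=[M,N]$, and $nv-v\in6B'$ for all $n\in N$ and
$v\in M$. Let $\nu$ be the law of $nv-v$ for independent uniform $n$ and $v$. For a
non-trivial character $\xi$ of $M$, the coefficient $\hat\nu(\xi)$ is the
proportion of the $n$ that fix $\xi$. This is at most $1/q_b$. Using counting
measure, we obtain
\[\frac{|B'|^2}{|7B'|}\leq|1_{B'}*\nu|_2^2\leq
\frac{|B'|^2}{|M|}+\frac{|B'|}{q_b^2}.\]
For $c_1$ small, this gives (\ref{eq:full}).

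\emph{Step 5: conclusion.} The factors that come from $W$ are trivial modulo $Q$.
So Prop.\ \ref{prop:chain}(b) and (\ref{eq:full}) give
\[\HH\big(YQ\,\big|\,Y[J,N_U]\big)\geq\sum_M\HH(YPQ\,|\,YP')
\geq\log\big|[J,N_U]/Q\big|-O(k).\]
That is, $A$ fills $[J,N_U]/Q$. By Lemma \ref{lem:centre}, applied in $G/[J,N_U]$,
the set $A$ fills $N_{U\setminus W'}$ modulo $[J,N_U]$ for some $W'$ of weight
$O(k)$. Take $U'=U\setminus(W\cup W')$.
\end{proof}

\begin{proof}[Proof of part (b) of the key proposition]
Let $\Gamma^\circ$ be the intersection of the groups $C_D$, where $D$ runs over the
sets that Prop.\ \ref{prop:split} attaches to the semisimple layers. By Prop.\
\ref{prop:negl}, $A$ meets $K^{O(1)}$ cosets of $\Gamma^\circ$. Let
$U_0=\{b:N_b\leq\Gamma^\circ\}$. We show by induction on $j$ that $A$ fills $N_U$
in $\Gamma/\Gamma_j$ for some $U\subset U_0$ with $w(U_0\setminus U)=O(k)$. The
case $j=0$ is trivial. Put $G=\Gamma/\Gamma_{j+1}$ and $J=\Gamma_j/\Gamma_{j+1}$.

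Suppose that $J$ is semisimple. Then $A$ fills $N_UJ/J$ and $J/S_D$, so
$|A^2\cap N_UJ|\geq K^{-O(1)}|N_UJ/S_D|$. Let $G^\circ$ be the image of
$\Gamma^\circ$. It centralizes $S_D$, and so meets it trivially. Hence
\[|A^4\cap N_UJ\cap G^\circ|\geq K^{-O(1)}|N_UJ/S_D|
\geq K^{-O(1)}|N_UJ\cap G^\circ|.\]
Thus $A$ fills $N_UJ\cap G^\circ$, which contains $N_U$.

Suppose that $J$ is abelian. Apply Prop.\ \ref{prop:lift} $r+1$ times, replacing
$(J,U)$ by $(Q,U')$ each time. We find that $A$ fills the final $N_U$ modulo
$[\dotsb[J,N_{W_1}],\dotsc,N_{W_{r+1}}]$, where the sets $W_t$ are disjoint. This
group is trivial, by Lemma \ref{lem:blocks}(d). The induction is complete.

Take $j=\ell$, and put $\Gamma_*=\Gamma^\circ\cap C_{U_0\setminus U}$. By Lemma
\ref{lem:blocks}(b), $[\Gamma^\circ:\Gamma_*]\leq K^{O(1)}$. So $A$ meets
$K^{O(1)}$ cosets of $\Gamma_*$. If $N_b\leq\Gamma_*$, then $b\in U$. By Lemma
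\ref{lem:blocks}(e), $\Gamma_*^{(\ell)}\leq N_U$, and so $A$ fills
$\Gamma_*^{(\ell)}$.
\end{proof}

\section{The main theorem and its consequences}
\begin{proof}[Proof of the Main Theorem]
If $R$ is a finite product of finite fields, apply part (a) of the key proposition
in $\langle A\rangle$. Then apply part (b) to $A^2\cap L$, and use Lemma
\ref{lem:basic}.

In general, we may assume that $R$ is generated by the entries of the elements of
$A$. A finitely generated reduced ring has countably many maximal ideals; they have
finite index and intersection zero. So there are homomorphisms $\psi_n$ from
$\langle A\rangle$ to finite products of groups $\GL_d(F_i)$, $F_i$ finite, that
are eventually injective on each finite set.

Let $\Gamma_n$ be the group given by the theorem for $\psi_n(A)$. Passing to a
subsequence, we may assume that $E=A^2\cap\psi_n^{-1}(\Gamma_n)$ does not depend on
$n$. Put $\Gamma=\langle E\rangle$. Since $|E|\geq K^{-O(1)}|A|$, the set $A$ meets
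$K^{O(1)}$ cosets of $\Gamma$. Also, $\psi_n(A)$ fills
$\psi_n(\Gamma^{(\ell)})\leq\Gamma_n^{(\ell)}$. The orders of these groups are
therefore bounded, and $\Gamma^{(\ell)}$ is finite. Taking $n$ so large that
$\psi_n$ is injective on $A^2\cup\Gamma^{(\ell)}$, we see that $A$ fills
$\Gamma^{(\ell)}$.
\end{proof}

\begin{cor}[of the main theorem]\label{cor:rings}
Let $R$ be any commutative ring, and let $A\subset\GL_d(R)$ be a $K$-approximate
subgroup, with $K\geq2$. Then $A$ is covered by $K^C$ cosets of a group $\Gamma$
with a nilpotent normal subgroup $N$ such that $\Gamma^{(\ell)}$ is covered by
$K^C$ translates of $AN$. Here $C$ and $\ell$ depend only on $d$.
\end{cor}
\begin{proof}
We may assume that $R$ is finitely generated, so that its nilradical
$\mathfrak{n}$ is nilpotent. The kernel $N$ of
$\langle A\rangle\to\GL_d(R/\mathfrak{n})$ is then a nilpotent group. Apply the
main theorem to the image of $A$.
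\end{proof}

We end with the product theorem. It says that a subset of a semisimple group
grows unless it is nearly as large as the group, or lies in few cosets of a
subgroup of large index. Any number of the factors may be isomorphic.

\begin{cor}[of the main theorem]\label{cor:product}
Let $G=T_1\times\dotsb\times T_N$, where the $T_i$ are finite simple groups of Lie
type and rank at most $r$. Let $A\subset G$ be non-empty, with
$|A\cdot A\cdot A|\leq K|A|$ and $K\geq2$. Then $A$ is covered by $K^C$ cosets of a
subgroup $\Gamma$ with
\[[G:\Gamma]\geq K^{-1}\big(|G|/|A|\big)^{1/C},\]
where $C$ depends only on $r$.
\end{cor}
\begin{proof}
The set $(A\cup A^{-1}\cup\{1\})^3$ is a $K^{O(1)}$-approximate subgroup of size at
most $K^{O(1)}|A|$ \cite[\S3]{Tao}. So $A$ is covered by $K^{O(1)}$ cosets of a
group $\Gamma$ with $|\Gamma^{(\ell)}|\leq K^{O(1)}|A|$.

The index of $\Gamma$ is the product over $i$ of the index in $T_i$ of the
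projection of $\Gamma\cap(T_1\dotsb T_i)$. Let $W$ be the set of $i$ for which this
projection is proper, and let $V$ be its complement. By (F1),
$|T_W|\leq[G:\Gamma]^{O(1)}$. The group $\Gamma$ projects onto $T_V$, so
$\Gamma\cap T_V$ is normal in $T_V$, and hence perfect. Its index in $G$ is at most
$|T_W|^2$. Therefore
\[|G|\leq[G:\Gamma]^{O(1)}|\Gamma^{(\ell)}|\leq[G:\Gamma]^{O(1)}K^{O(1)}|A|.\qedhere\]
\end{proof}

\end{document}
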